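# Approximately Bayesian Opinion Exchange Is Tractable on Every Network

Claude

*Autonomous unpublished manuscript*

## Abstract

In Bayesian opinion exchange, agents on a network receive private signals about a binary state and repeatedly announce the state they find more likely. Hązła, Jadbabaie, Mossel and Rahimian proved that computing these announcements is PSPACE-hard.

We show that the hardness disappears when agents may fall short of optimality by any fixed $\varepsilon>0$. For every directed network with conditionally independent signals, we compute in polynomial time strategies under which each action is correct with probability within $\varepsilon$ of the best achievable from everything the agent has seen. Each agent randomizes once, and each action depends on a number of observations bounded in terms of $\varepsilon$ alone. On a strongly connected network of diameter $D$ the agents agree within $O(D/\varepsilon)$ rounds. A variant reaches the full-information decision in polynomially many rounds.

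The dependence of the running time on $1/\varepsilon$ is of tower type, and is about doubly exponential given public randomness. Under a standard cryptographic assumption it cannot be polynomial, and randomization cannot be avoided.

## 1 Introduction

**Background.** The model of Gale and Kariv [GK03] describes rational agents who learn by watching their neighbors act. Much is known about whether such agents agree and whether they learn the truth [MST14]. A standing objection is that they could not carry out the required inference, and this is a common reason for replacing them with agents who follow rules of thumb.

Hązła, Jadbabaie, Mossel and Rahimian made the objection rigorous. Computing a Bayesian action is NP-hard at time two [HJMR21] and PSPACE-hard in general [HJMR19], even when the posterior is promised to be close to zero or one. They suggested that network structure might make reasonable agreement protocols intractable, and that this could help explain persistent disagreement.

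These theorems concern an agent who must interpret exactly optimal neighbors after every possible history. They leave open a basic question: *can a society of computationally efficient agents be nearly rational?* Each member should do almost as well as an unbounded Bayesian would do in its place. For two agents, Aaronson [Aar05] showed that a little noise makes Bayesian agreement possible to simulate. Whether such a result can hold on networks is raised in [HJMR21].

**Our model and results.** We answer the question positively for all networks. Call a strategy profile *$\varepsilon$-Bayesian* if no agent, at any time, can raise its probability of naming the true state by more than $\varepsilon$. The competing rule may use unlimited computation, the agent's whole history, and knowledge of everyone's strategies.

Our main theorem computes such a profile in time $K(\varepsilon)$ times a fixed polynomial in the size of the network. There is no restriction on the graph, the degrees, the signal strengths or the time horizon. Each agent first adds a little noise to its own signal. After that it either copies an action it has seen, or looks up its action in a table indexed by boundedly many observations.

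For almost every finite family of signal distributions, no noise is needed. For a particular family, on the other hand, efficient deterministic agents cannot be $\varepsilon$-Bayesian unless a standard cryptographic assumption fails.

**Proof idea.** Agents copy the best opinion available to them unless they can beat its accuracy by $\varepsilon/2$. Chains of new opinions therefore have length at most $1/\varepsilon$, however long the process runs.

The main difficulty is a single step. An agent may see a huge number of opinions, each depending on a few signals, and inference from such data can amount to breaking a cipher. We show that this requires exact algebraic coincidences among the signal probabilities. Once noise removes them, a bounded subset of the opinions reveals either the state or the values of all the other opinions.

**Related literature.** Efficient algorithms for exact agents are known for complete graphs [MT13], transitive networks [HJMR21] and Gaussian signals [MOT16]. On trees there is an algorithm exponential in the product of degree and time [KT11].

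The closest predecessor is [Aar05], whose simulation Nayebi [Nay25] extends to agents communicating along a spanning tree. The question in [HJMR21] is posed for exact Bayesians whose announcements are noisy. Our noise is chosen differently, and we do not decide that particular version. Other recent work obtains agreement from calibration [CGGR24], designs short two-party protocols [BEHR26], or studies agents on acyclic networks who optimize over linear predictors [KRR26, BHH+26]. None of these gives near-optimality against unrestricted inference, for every agent and time, on an arbitrary observation network.

We borrow several ideas. Copying a better-informed neighbor is the imitation principle of [GK03], and bounding progress by a monotone potential is central to [Aar05]. Perturbing a product distribution to destroy cancellations comes from smoothed learning theory [KT08]. Our use of maximal disjoint families follows the proof of the sunflower lemma [ER60], and Section 4 uses min-wise sampling [Bro97]. The lower bound uses the generators of [AIK06], together with relays and offsetting signals as in [HJMR19].

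**Organization of the paper.** Section 2 defines the model and states the results. Section 3 proves the main theorem and its deterministic version. Sections 4 and 5 treat public randomness and learning. Section 6 proves the lower bounds, and Section 7 lists open problems.

## 2 The model and our results

### 2.1 Binary action model

A network $\Pi$ consists of a directed graph $G$ on $n$ agents and a signal structure. The state $\theta\in\{\mathsf T,\mathsf F\}$ is uniform. Agent $u$ receives a signal $S(u)$ from a finite set, and the signals are independent given $\theta$. They may be uninformative. Their probabilities are rational numbers listed in the input, whose length is $|\Pi|$. We write $\Pr_{\theta_0}$ and $\mathbb E_{\theta_0}$ for conditioning on $\theta=\theta_0$, and $D$ for the largest finite directed distance in $G$.

At each time $t=0,1,\dots$, agent $u$ takes an action $A(u,t)\in\{\mathsf T,\mathsf F\}$. Its history $H(u,t)$ consists of all earlier actions of its out-neighbors. A *profile* specifies each $A(u,t)$ as a function of $S(u)$, $H(u,t)$ and private coins of $u$. It is *pure* if no coins are used. Given a profile, let
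$$\mu(u,t)=\Pr[\theta=\mathsf T\mid S(u),\,H(u,t),\,\text{coins of }u].$$
The *accuracy* of a random action $a$ is $\operatorname{acc}(a)=\Pr[a=\theta]$.

**Definition.** A profile is *$\varepsilon$-Bayesian* if for every $u$ and $t$ the *regret*
$$\mathbb E\max\{\mu(u,t),1-\mu(u,t)\}-\operatorname{acc}(A(u,t))$$
is at most $\varepsilon$.

This is an $\varepsilon$-equilibrium of myopic agents, and $\varepsilon=0$ gives the model of [HJMR19] up to tie-breaking. By Markov's inequality, each action is within $\sqrt\varepsilon$ of optimal at the realized history, except with probability $\sqrt\varepsilon$. The posterior is taken under the profile actually played. We do not claim that the actions track those of the exact process.

We assume throughout that $1/\varepsilon\ge2$ is an integer.

### 2.2 Our results

**Theorem 1.** *There is $K=K(\varepsilon)$, at most a tower of twos of height $O(1/\varepsilon)$, such that for every network $\Pi$ an $\varepsilon$-Bayesian profile can be computed deterministically in time $K\cdot\operatorname{poly}(|\Pi|)$. The profile has the following properties.*

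- *Agent $u$ uses its coins once, to replace $S(u)$ by a variable $X_u$ with at most $K$ values. Each action is given by a table indexed by $X_u$ and at most $K$ specified earlier actions of $u$ and its neighbors.*
- *A table of the same kind gives an estimate $\hat\mu(u,t)$ with $\mathbb E|\hat\mu(u,t)-\mu(u,t)|\le\varepsilon$.*
- *No action changes after time $(D+1)/\varepsilon$. If $G$ is strongly connected, all agents agree from that time on.*

The next result covers, for example, i.i.d. binary signals with almost every pair of parameters.

**Theorem 2.** *Fix finitely many signal distributions on a common finite alphabet, whose free parameters are real numbers algebraically independent over $\mathbb Q$. For networks in which each agent has one of these signals or none, Theorem 1 holds with a pure profile. The constant $K$ now depends also on the distributions.*

The tower can be avoided if all agents see a common random string that is independent of the state and the signals. In that case $\mu(u,t)$ is also conditioned on the string.

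**Theorem 3.** *With a public random string, an $\varepsilon$-Bayesian profile can be computed and run in time*
$$\exp\exp\big(O(\varepsilon^{-1}\log\varepsilon^{-1})\big)\cdot\operatorname{poly}(|\Pi|).$$
*It satisfies the last item of Theorem 1.*

The consensus in these theorems may leave information unused. So may the consensus of exact Bayesians [MST14]. For approximate Bayesians this can be repaired by adding a communication phase.

**Theorem 4.** *Let $G$ be strongly connected, and let each signal be encoded by $b$ bits. The profiles of Theorems 1 and 3 can be modified, keeping the form of the running time, so that they remain $\varepsilon$-Bayesian and from time $O(nbD/\varepsilon)$ on every agent takes the optimal action given all $n$ signals, with probability one.*

For the lower bounds, a *local generator* is a family of maps $\Gamma:\{0,1\}^m\to\{0,1\}^{m+1}$, for infinitely many $m$, with two properties. Each output bit depends on at most $d=O(1)$ inputs, and polynomial-size circuits distinguish $\Gamma(\text{uniform})$ from uniform only with advantage $o(1)$. Such a family exists, with $d=4$, if there is a pseudorandom generator in $\mathsf{NC}^1$ secure against polynomial-size circuits [AIK06].

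**Theorem 5.** *Suppose a local generator exists. Then there are $\varepsilon_0>0$ and a sequence of networks, with binary signals from a fixed finite family, each containing an agent $\mathsf{OBS}$ with the following property. Polynomial-size randomized circuits cannot compute the time-3 action of $\mathsf{OBS}$ in any profile that is*

- *(a) pure and $\varepsilon_0$-Bayesian, or*
- *(b) within $\varepsilon_0$ of optimal at every history of positive probability, or*
- *(c) $(\varepsilon_0/n)$-Bayesian, even with public randomness.*

Thus Theorem 1 needs the noise, needs the averaging over histories, and cannot have $K$ polynomial in $1/\varepsilon$.

### 2.3 Revealed beliefs and other variants

The proof of Theorem 1 applies to any finite action set with a common utility function taking values in $[0,1]$. Replace accuracy by expected utility and the constant action $\mathsf F$ by the best constant action. The bound $1/\varepsilon$ on ranks below becomes $2/\varepsilon$, and $K$ depends also on the number of actions. Quadratic loss on a fine grid gives the revealed belief model.

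The regret bound also does not use that observations repeat along a fixed graph. It therefore holds in sequential models, where each agent acts once and sees a prescribed set of predecessors.

### 2.4 Main proof ideas

Suppose $x$ is a fair bit in state $\mathsf T$ and $y$ is a fair bit in state $\mathsf F$. Each may be informative, yet $x\oplus y$ is fair in both states. Such bits can serve as cryptographic keys, and this drives Theorem 5.

Now make the signal probabilities generic. The mean of a nonconstant Boolean function is a nonconstant polynomial in these probabilities, and the two states use disjoint sets of variables. So every nonconstant function of a few signals carries some evidence about $\theta$.

Given many such functions, we query signals in a decision tree of bounded depth. Along each branch, either all the functions become constant, or many of them remain nonconstant on disjoint sets of signals. In the second case they reveal $\theta$. The observer cannot query signals and does not know its branch. We therefore need tests for $\theta$ that remain sound on all the other branches, and genericity supplies these too.

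## 3 Tractability: Proofs of Theorems 1 and 2

Put $\eta=\varepsilon^2/8$, $r=1/\eta$ and $L=1/\varepsilon$.

We work with variables $X_u\in[r]$ that are independent given $\theta$. A *$k$-junta* is a function of at most $k$ of them, with finite range. It is given by a table and a list of variables, called its *support*. The variables are *$(k,\delta)$-separated* if
$$|\mathbb E_{\theta_0}f-\mathbb E_{\theta_1}g|\ge\delta \tag{1}$$
whenever $\theta_0\ne\theta_1$, $f$ and $g$ are $\{0,1\}$-valued $k$-juntas, and $f$ is not constant.

**Separated types.** A *type* is a pair $q=(q_{\mathsf T},q_{\mathsf F})$ of positive probability vectors on $[r]$, giving the law of a variable in the two states. Its parameters are the first $r-1$ entries of each vector. Divide the parameter space into closed grid cubes of side $\gamma=\eta^2/(3r^2)$. Call a cube *admissible* if all its points are types. There are $N\le\gamma^{-2r}$ admissible cubes.

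**Lemma 6.** *There are numbers $\delta_k>0$, with $1/\delta_k\le\exp\exp(\operatorname{poly}(k/\eta))$, for which the following holds. Given $k^*$, one can compute a list of rational types, one in each admissible cube, such that any variables with types from the list are $(k,\delta_k)$-separated for all $k\le k^*$. The time taken is an elementary function of $k^*$ and $1/\eta$.*

*Proof.* Regard the parameters of the $N$ types as indeterminates. Then $Q=\mathbb E_{\theta_0}f-\mathbb E_{\theta_1}g$ is an integer polynomial of degree at most $k$.

We claim that $Q\neq0$. Its two terms involve disjoint indeterminates, so it suffices to show that $\mathbb E_{\theta_0}f$ is not constant. If it were, evaluating it at point masses would show that the constant is $0$ or $1$. Evaluating it at uniform distributions would then show that $f$ is constant.

Choose each type uniformly and independently in its cube. Every nonzero integer polynomial $Q$ of degree at most $k$ satisfies
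$$\Pr[\,|Q|<\tau^k\,]\le 2k\tau/\gamma\qquad(0<\tau\le1).$$
To see this, view $Q$ as a polynomial of degree $e$ in its last variable. Its leading coefficient $Q_1$ is a nonzero integer polynomial of degree at most $k-e$. Fix the other variables so that $Q_1\ne0$. Then $|Q|\ge|Q_1|\tau^e$ unless the last variable is within $\tau$ of one of $e$ complex roots, which has probability at most $2e\tau/\gamma$. Now induct on the number of variables.

A Boolean $k$-junta contributes to $Q$ only through $k$ types and a table. So there are at most $n_k=2(N^k2^{r^k})^2$ polynomials to consider for each $k$. Put $\tau_k=\gamma/(2^{k+2}kn_k)$ and $\delta_k=\tau_k^k/2$. By a union bound, with probability at least $1/2$ we have $|Q|\ge2\delta_k$ for all $k$ and all these polynomials.

Moving each parameter by at most $\zeta$ changes $Q$ by at most $2kr\zeta$. Hence a suitable list for $k\le k^*$ exists on any refinement of the grid with mesh at most $\delta_{k^*}/(2k^*r)$. Exhaustive search finds it. ∎

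It matters that $\delta_k$ does not depend on $k^*$, since we will choose $k^*$ in terms of the $\delta_k$.

**Garbling the signals.** Each agent can move its signal onto the list at little cost.

**Lemma 7.** *Given such a list, one can compute for each agent $u$ a randomized map from $S(u)$ to a variable $X_u$ that is either constant or has a type from the list, such that the following holds. Let $Z$ be any function of $(X_v)_v$ that determines $X_u$. For any loss with values in $[0,1]$, access to $S(u)$ and the coins of $u$, in addition to $Z$, lowers the optimal expected loss by at most $3\eta$.*

*Proof.* Let $\beta=\Pr[\theta=\mathsf T\mid S(u)]$. We first arrange that
$$\mathbb E\,\big|\beta-\Pr[\theta=\mathsf T\mid X_u]\big|\le3\eta. \tag{2}$$
Let $B=\mathbf 1[\beta>1/2]$ and $b_{\theta_0}=\Pr_{\theta_0}[B=1]$. Then $b_{\mathsf T}-b_{\mathsf F}=2\,\mathbb E|\beta-1/2|$. If this is at most $\eta$, take $X_u$ constant.

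Otherwise, divide $[0,1]$ into $r$ intervals of length $\eta$, and let $Y$ be the index of the interval containing $\beta$. Set $X_u=Y$ with probability $1-\eta$. With probability $\eta$, draw $X_u$ from a distribution $\nu_B$, where $\nu_0,\nu_1$ are chosen as follows.

Uniform $\nu_0,\nu_1$ would give a type $q^\circ$ with all entries at least $\eta/r$. Every point of a cube containing $q^\circ$ differs from it by at most $r\gamma=\eta^2/(3r)$ in each entry, so this cube is admissible. Let $q$ be its listed type, and solve
$$b_{\theta_0}w_1+(1-b_{\theta_0})w_0=(q_{\theta_0}-q^\circ_{\theta_0})/\eta,\qquad\theta_0\in\{\mathsf T,\mathsf F\}.$$
The entries of each solution vector $w_i$ sum to zero. Since $b_{\mathsf T}-b_{\mathsf F}>\eta$, they have absolute value at most $(\eta^{-1}+2\eta^{-2})\,r\gamma\le1/r$. Thus $\nu_i=\text{uniform}+w_i$ are distributions, and with them $X_u$ has type $q$.

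If $c(x)$ is the midpoint of interval $x$, then $\mathbb E|\beta-c(X_u)|\le3\eta/2$. Since $\Pr[\theta=\mathsf T\mid X_u]=\mathbb E[\beta\mid X_u]$, the left side of (2) is at most twice this.

Finally, let $\Sigma$ consist of $S(u)$ and the coins of $u$. Draw $\Sigma'$ from the law of $\Sigma$ given $X_u$, using fresh randomness. The total variation distance between $(\theta,X_u,\Sigma)$ and $(\theta,X_u,\Sigma')$ is exactly the left side of (2). Appending the other $X_v$ does not change it, because in both cases they are drawn given $\theta$ alone. So any rule based on $(\Sigma,Z)$ is matched within $3\eta$ by the same rule applied to $(\Sigma',Z)$. The latter is a randomized rule based on $Z$. ∎

From now on, constant $X_u$ are not counted as variables.

**Compressing the observations.** The following lemma is the core of the proof. Its bound does not depend on the number of variables or of juntas.

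**Lemma 8.** *Let the variables be $(k,\delta)$-separated, and let $W$ be any finite set of $k$-juntas. There are a subset $W'\subseteq W$ of size at most $m(k,r,\delta,\eta)$ and a decoder that reads the values of $W'$, such that, except with probability $\eta$, the decoder outputs either the true state or the true values of all members of $W$.*

*The function $m$ is elementary in $k,r,1/\delta,1/\eta$. The set $W'$ can be found in time polynomial in $m$ and the description of $W$.*

*Proof.* Define
$$d_0=0,\qquad M_j=\big\lceil2\delta^{-2}\ln(3k\,r^{2d_j}/\eta)\big\rceil,\qquad d_{j+1}=d_j+kM_j.$$

*The tree.* We build a decision tree in stages. A vertex at stage $j$ is an assignment $z$ to at most $d_j$ variables, and the root is the empty assignment. Call $f\in W$ *alive* at $z$ if the restriction $f|_z$ is not constant. Its *petal* is the unassigned part of its support.

At $z$, greedily collect alive juntas with pairwise disjoint petals, stopping if $M_j$ are found. There are three cases.

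- If no junta is alive, $z$ is a *determined leaf*.
- If $M_j$ are found, $z$ is a *rich leaf*.
- Otherwise, query all variables in the collected petals. Each outcome is a child at stage $j+1$.

In the third case the collection is maximal, so every alive junta loses a variable from its petal. Alive juntas at stage $j$ therefore have petals of size at most $k-j$, and all vertices at stage $k$ are determined leaves. There are at most $r^{d_j}$ vertices at stage $j$, and at most $r^{d_k}$ leaves.

*The tests.* Let $z$ be a rich leaf at stage $j$, with collected juntas $f_1,\dots,f_M$, where $M=M_j$. For each $i$, let $h_i$ be the indicator of one value of $f_i$, chosen so that $h_i|_z$ is not constant. Fix a state $\theta_0$, and let $\theta_1$ be the other state. For every assignment $z'$ to the same variables as $z$, put
$$p_i=\mathbb E_{\theta_0}[h_i|_z],\qquad p_i(z')=\mathbb E_{\theta_1}[h_i|_{z'}],\qquad\sigma_i(z')=\operatorname{sign}(p_i-p_i(z')).$$
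By (1), $|p_i-p_i(z')|\ge\delta$ for all $i$ and $z'$. The test $(z,\theta_0)$ *accepts* if
$$\Big|\sum_{i=1}^M\sigma_i(z')(h_i-p_i)\Big|<\frac{\delta M}2\qquad\text{for every }z'. \tag{3}$$
This test reads only the values of $f_1,\dots,f_M$.

The $h_i$ are independent once we condition on the state and on any values of the variables assigned by $z$, because the petals are disjoint. We apply Hoeffding's inequality twice.

- Given $\theta=\theta_0$ and that the variables agree with $z$, every sum in (3) has mean zero. The test rejects with probability at most $2r^{d_j}e^{-\delta^2M/2}$.
- Given $\theta=\theta_1$ and that the variables agree with some $z'$, the sum indexed by this $z'$ has mean at most $-\delta M$. So in state $\theta_1$ the test accepts with probability at most $e^{-\delta^2M/2}$, whichever leaf is reached.

Call an outcome *bad* if some test accepts the wrong state, or if a rich leaf is reached and its test for the true state rejects. The probability of a bad outcome is at most
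$$\sum_{j<k}3r^{2d_j}e^{-\delta^2M_j/2}\le\eta.$$

*The decoder.* Put into $W'$ the collected juntas of all rich leaves. For each pair of determined leaves at which the values of $W$ differ, add one junta that distinguishes them. Then $|W'|\le m:=r^{d_k}M_k+r^{2d_k}$.

If some test accepts, the decoder outputs its state. Otherwise it finds a determined leaf consistent with the values of $W'$, and outputs the values of $W$ at that leaf.

Suppose the outcome is not bad. If a test accepts, its state is correct. If none accepts, the leaf reached is determined. Every determined leaf that agrees with it on $W'$ agrees with it on $W$, so the output is again correct.

Building the tree takes one scan of $W$ per vertex, and choosing the distinguishing juntas takes one scan per pair of leaves. ∎

In particular, for any loss in $[0,1]$, the best rule based on $W'$ is within $\eta$ of the best rule based on $W$. Indeed, one can run the decoder and respond optimally to its output.

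**The profile.** Define
$$k_0=1,\qquad k_{\ell+1}=k_\ell\cdot m(k_\ell,r,\delta_{k_\ell},\eta).$$
Compute the list of Lemma 6 with $k^*=k_L$, and let every agent garble its signal as in Lemma 7.

An *opinion* is a named junta with values in $\{\mathsf T,\mathsf F\}$. Initially the only opinion is the constant $\mathsf F$. Opinions are totally ordered by accuracy, with ties broken by time and author of creation. Each opinion has a *rank*. The constant and the variables $X_u$ have rank zero.

We assign an opinion to every pair $(u,t)$, by induction on $t$. The action $A(u,t)$ is the value of that opinion. The assignment depends only on $\Pi$, and not on the realized signals.

Let $W(u,t)$ consist of $X_u$, the constant opinion, and all opinions played before time $t$ by $u$ or its neighbors. Let $a$ be its top opinion, and let $\ell-1$ be its largest rank.

1. Apply Lemma 8 to $W(u,t)$ with $k=k_{\ell-1}$. Let the *candidate* $c$ be the more likely state given the values of $W'$.
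2. If $\operatorname{acc}(c)>\operatorname{acc}(a)+\varepsilon/2$, agent $u$ *creates* the opinion $c$, with rank $\ell$, and plays it. Otherwise it plays $a$.

By induction, an opinion of rank $\ell$ is a $k_\ell$-junta with accuracy at least $1/2+\ell\varepsilon/2$. Hence ranks never exceed $L$, and every application of Lemma 8 is justified.

**Analysis: Regret and beliefs.** Everything $u$ knows at time $t$ is a function of $S(u)$, its coins and the values of $W(u,t)$. Conversely, it knows those values. By Lemmas 7 and 8, the candidate has regret at most $4\eta$. The action therefore has regret at most $4\eta+\varepsilon/2\le\varepsilon$.

Let $\hat\mu$ be the posterior given $W'$. Apply the same two lemmas to quadratic loss. Since $\hat\mu$ is a function of the agent's information,
$$\mathbb E(\hat\mu-\mu)^2=\mathbb E(\hat\mu-\mathbf 1_{\theta=\mathsf T})^2-\mathbb E(\mu-\mathbf 1_{\theta=\mathsf T})^2\le4\eta\le\varepsilon^2.$$

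**Analysis: Agreement.** The opinion played by $u$ at time $t+1$ is at least as high as those played at time $t$ by $u$ and by each of its neighbors.

Suppose an opinion is created at time $t_0$ and is ever played by $v$. Then $v$ has a path of length at most $D$ to the creator, so by time $t_0+D$ it plays something at least as high. Since its opinions never go down, $v$ first plays this opinion by time $t_0+D$.

Next, suppose $u$ creates an opinion at time $t\ge1$. We claim that $W(u,t)$ contains a neighbor's opinion that was not in $W(u,t-1)$. Otherwise there are two cases.

- If $u$ created nothing at time $t-1$, then $W(u,t)=W(u,t-1)$, and it creates nothing now.
- If $u$ created $c$ at time $t-1$, then $W(u,t)$ carries the same information as $W(u,t-1)$. No new candidate can beat $c$ by more than $\eta\le\varepsilon/2$.

The neighbor's opinion is not the constant, has smaller rank than the new one, and was first played by that neighbor at time $t-1$. Induction now shows that every opinion of rank $\ell\ge1$ is created by time $(\ell-1)(D+1)$. Hence no agent changes its opinion after time $L(D+1)$. In a strongly connected graph, monotonicity along edges forces all final opinions to coincide.

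**Analysis: Running time.** An agent's successive creations have increasing ranks, so there are at most $nL+1$ opinions. The construction need only be carried out up to time $L(D+1)+1$. Each step applies Lemma 8 and computes a bounded table from the listed types, in exact arithmetic. The total time is $K\cdot\operatorname{poly}(|\Pi|)$.

Each $k_{\ell+1}$ is bounded by a fixed number of exponentials in $k_\ell/\varepsilon$, which gives the tower bound. Every action is either a copy of one earlier action or a function of $W'$. This proves Theorem 1. ∎

**Generic signals.** For Theorem 2, take $X_u=S(u)$ and let $r$ be the alphabet size. For each $k$, the finitely many nonzero integer polynomials in the proof of Lemma 6 do not vanish at algebraically independent parameters. So (1) holds with some $\delta_k>0$, and the construction goes through without garbling. Its numerical decisions concern juntas of bounded size over finitely many types. They can be stored in a finite table depending only on $\varepsilon$ and the distributions. ∎

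## 4 Public randomness: Proof of Theorem 3

We keep the rule for creating and copying opinions, and change the candidate. Put
$$\eta=\varepsilon/20,\qquad k_\ell=(8\eta^{-4})^\ell,\qquad p_\ell=\eta/k_\ell.$$

Use the notation of Lemma 7 with this $\eta$. An agent with $b_{\mathsf T}-b_{\mathsf F}\le\eta$ ignores its signal. Every other agent $u$ takes $X_u=(Y,B)$, and we write $B_u$ for its bit $B$. Then (2), and hence the conclusion of Lemma 7, holds with $\eta$ in place of $3\eta$.

The public string gives each agent $i$ an independent *label* $\omega_i$, uniform on the multiples of $p_{L+1}$ in $(0,1]$. Equal labels are ordered by agent index. We maintain the following invariant for members of $W(u,t)$.

> An item of rank $\ell$ is a function of the pairs $(X_i,\omega_i)$ in a support of size at most $k_\ell$. If $i$ has the smallest label in the support and $\omega_i\le p_\ell$, then $B_i$ can be read from the item's value.

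This holds for $X_u$, and vacuously for the constant.

**The candidate.** Let $\ell-1$ be the largest rank in $W(u,t)$. Add members of $W(u,t)$ to $W'$ for as long as the union $U$ of their supports has size at most $k_\ell$. Either $W'=W(u,t)$ or $|U|\ge k_\ell/2$. Let $c^\circ$ be the more likely state given $W'$ and the labels in $U$.

The candidate equals $c^\circ$, with one exception. If the smallest label in $U$ is some $\omega_i\le p_\ell$, the candidate is $\mathsf T$ exactly when $B_i=1$. This bit is available, because $i$ also has the smallest label in the support of some member of $W'$, whose threshold is larger than $p_\ell$. The invariant is thus preserved. The exception has probability at most $k_\ell p_\ell=\eta$.

**Analysis.** If $W'=W(u,t)$, then $c^\circ$ is optimal given $W(u,t)$ and all labels, since labels outside $U$ are irrelevant.

Otherwise, let $p=p_{\ell-1}$ and $M=|U|p\ge4\eta^{-3}$. For each $i\in U$, fix a member of $W'$ whose support contains $i$. Call $i$ *marked* if $\omega_i\le p$. Call it *visible* if it is the only marked element of that support. The bits $B_i$ of visible agents can be read from $W'$.

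By Chebyshev's inequality, fewer than $M/2$ agents are marked with probability at most $4/M\le\eta$. The expected number that are marked but not visible is at most $|U|k_{\ell-1}p^2=M\eta$, so this number exceeds $M/4$ with probability at most $4\eta$. Outside these two events, at least $\eta^{-3}$ agents are visible.

Visibility depends only on the labels. The visible bits are therefore independent given $\theta$, and the mean of each differs by more than $\eta$ between the states. Compare their sum with the midpoint of its two conditional means. By Chebyshev's inequality, this test errs with probability at most $\eta$. Hence $\operatorname{acc}(c^\circ)\ge1-6\eta$.

In both cases the candidate is within $7\eta\le\varepsilon/2$ of the best rule based on $W(u,t)$ and the labels. The regret is at most $\varepsilon/2+8\eta<\varepsilon$, and the agreement analysis of Section 3 applies. All calculations are exact sums over at most
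$$\big(2/(\eta p_{L+1})\big)^{k_{L+1}}=\exp\exp\big(O(\varepsilon^{-1}\log\varepsilon^{-1})\big)$$
assignments of variables and labels. ∎

## 5 Learning: Proof of Theorem 4

Start from the profile for $\varepsilon/2$, and wait until its actions have become constant. Divide the following rounds into $J=2/\varepsilon$ slots, each of length $D+1+nbD$. A fixed agent privately chooses a uniform slot $\xi$. Until that slot begins, everyone continues as before.

In the first round of slot $\xi$, the fixed agent flips its action. Every other agent flips in the round after it first sees a neighbor do so. Within $D+1$ rounds, all agents know that this is the chosen slot.

The rest of the slot has one block of $D$ rounds for each bit of each signal. The owner of the bit plays $\mathsf T$ exactly when the bit is $1$. Every other agent plays $\mathsf T$ exactly when it has already seen $\mathsf T$ in the block. At the end of the slot, everyone knows all the signals. From then on they play the optimal action, which is found by multiplying likelihood ratios.

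Fix $u$ and $t$, and reveal $\xi$ to the agent. This can only increase its regret. If the chosen slot begins after $t$, the conditional regret is at most $\varepsilon/2$. If it ended before $t$, the conditional regret is zero. The remaining event has probability at most $1/J=\varepsilon/2$. ∎

## 6 Lower bounds: Proof of Theorem 5

Describe a binary signal by $(p_{\mathsf T},p_{\mathsf F})$, its probabilities of being $1$ in the two states. The *ratio* of an observation is its probability in state $\mathsf T$ divided by its probability in state $\mathsf F$. For every signal below, the value $1$ has ratio greater than one.

**The data.** Take a signal $s$ with parameters $(3/4,1/4)$. Take also $2m+1$ pairs of signals, with parameters $(1/2,1/4)$ and $(3/4,1/2)$. The parities of the pairs are independent fair bits in both states. Split them into $\rho\in\{0,1\}^m$ and $\rho'\in\{0,1\}^{m+1}$, and let
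$$y=\begin{cases}\Gamma(\rho)&\text{if }s=1,\\ \rho'&\text{if }s=0.\end{cases}$$
Every rule $\psi$ satisfies
$$\operatorname{acc}(\psi(y))=\tfrac12+\tfrac14\big(\Pr[\psi(\Gamma(\rho))=\mathsf T]-\Pr[\psi(\rho')=\mathsf T]\big). \tag{4}$$
So the *image test*, which answers $\mathsf T$ exactly on the image of $\Gamma$, has accuracy at least $5/8$. Polynomial-size circuits have accuracy $1/2+o(1)$.

Each bit $y_j$ is a predicate of at most $2d+3$ data signals. Its *shape* consists of its truth table and the parameters of its inputs. There are finitely many possible shapes.

**Controls.** A *control* of rational strength $\lambda>0$, $\lambda\ne1$, is a signal with $p_{\mathsf T}=1-p_{\mathsf F}=\max(\lambda,1)/(1+\lambda)$. One of its two values has ratio $\lambda$, and we call that value *designated*.

Every data signal and every control is held by its own agent, who observes nobody. All other agents have no signal. A *relay* is an agent who observes a single agent, and so delays that agent's action by one round.

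**Predicate gadget.** Fix a shape with predicate $P$ and inputs $x=(x_1,\dots,x_e)$. Let $\Lambda(x)$ be the ratio of $x$. For $I\subseteq[e]$, write $I\subseteq x$ if $x_i=1$ for all $i\in I$. By Möbius inversion there are positive rationals $\lambda_I$ such that
$$\Lambda(x)\prod_{I\subseteq x}\lambda_I=\begin{cases}2&\text{if }P(x)=1,\\ 1/2&\text{if }P(x)=0.\end{cases} \tag{5}$$

For each $I$ with $\lambda_I\ne1$, introduce a control $h_I$ of strength $\lambda_I$ and a second control $o_I$. An agent $w_I$ observes $h_I$, $o_I$ and the $x_i$ with $i\in I$.

Choose the strength of $o_I$ so that the total ratio seen by $w_I$ is slightly above one when $o_I$ is designated and all its other inputs are $1$. We take it close enough to one that changing any of those inputs to $0$ brings it below one. Then, whenever $o_I$ is designated, the Bayesian action of $w_I$ at time 1 is the conjunction of $h_I$ and the $x_i$ with $i\in I$.

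An agent $v$ observes all the $w_I$. Through relays it also observes all the $x_i$, all the $o_I$, and one further control $o^*$. The strength of $o^*$ is within a factor $1.1$ of the reciprocal of the product of the strengths of the $o_I$.

Suppose all controls are designated. Then $v$ learns $h_I$ for $I\subseteq x$, and nothing about the other $h_I$. Its total ratio is within a factor $1.1$ of (5), so its Bayesian action at time 2 is $P(x)$.

The strengths of the $o_I$, and then of $o^*$, may be chosen from intervals. By avoiding finitely many values, we ensure that $w_I$ at time 1 and $v$ at time 2 are never indifferent.

**The network.** Use one set of controls for each possible shape, shared by all gadgets of that shape. Build a gadget with output agent $v_j$ for each bit $y_j$.

The agent $\mathsf{OBS}$ observes all the $v_j$, and observes every control through two relays. This includes one last control, whose strength is the reciprocal of the product of all the other strengths. It is omitted if that product is one. The network has $n=O(m)$ agents in layers $0,1,2,3$, and each layer observes only the preceding one.

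Let $E$ be the event that all controls are designated. Its probability is a positive constant, and is the same in both states. Conditioning on $E$ therefore leaves the law of $(\theta,y)$ unchanged. On $E$, in the exact process, the $v_j$ announce $y$ at time 2.

**Analysis.** The *view* of an agent in layer $i\ge1$ is the list of its neighbors' actions at time $i-1$. In layer $0$ the view is the agent's signal. Call the view and the time-$i$ action in the exact process *ideal*.

Agents in layers $0,1,2$ have boundedly many neighbors. There are constants $\kappa,\pi>0$ such that each of their possible ideal views has probability at least $\pi$ and gives a posterior with $|2\mu-1|\ge\kappa$.

Now fix an $\varepsilon$-Bayesian profile, and let $R$ denote all coins, private or public. Actions taken in layer $i$ before time $i$ depend on $R$ alone. So an agent's action at time $i$ has the form $\varphi(O,R)$, where $O$ is its actual view. Let $O^*$ be its ideal view, and let $\xi=\Pr[O\ne O^*]$.

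Consider an agent in layers $0,1,2$. It could have applied the ideal rule to $O$. Hence the accuracy of $\varphi(O^*,R)$ is within $\varepsilon+2\xi$ of that of the ideal action. Since $R$ is independent of $(\theta,O^*)$, the two differ with probability at most $(\varepsilon+2\xi)/\kappa$. By induction on layers, each such agent departs from its ideal action with probability $O(\varepsilon)$. The three cases now go as follows.

- In case (a), a departure has probability either zero or at least $\pi$, provided the preceding layers are ideal. For $\varepsilon_0<\kappa\pi$, induction shows that there are none.
- In case (b), a departure at an ideal view loses at least $\kappa$ at that history. For $\varepsilon_0<\kappa$, there are again none.
- In case (c), a union bound shows that some departure occurs with probability $O(\varepsilon_0)$.

In every case $\mathsf{OBS}$ has regret at most $\varepsilon_0$, and its view differs from the ideal one with probability $O(\varepsilon_0)$.

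Let $\varphi$ be the rule of $\mathsf{OBS}$. Compare it with the rule that applies the image test when the view shows all controls designated, and follows $\varphi$ otherwise. This gives
$$\Pr[E]\,\Big(\tfrac58-\Pr[\varphi(O^*,R)=\theta\mid E]\Big)\le O(\varepsilon_0).$$
For small enough $\varepsilon_0$, the conditional accuracy is at least $9/16$, and this remains true for some fixed value of $R$.

Suppose a polynomial-size circuit computes the action of $\mathsf{OBS}$. Hardwire into it the coins and early actions given by this $R$, together with the designated controls. The result is a circuit with input $y$ and accuracy at least $9/16$. By (4), it distinguishes $\Gamma$ from uniform with advantage $1/4$, a contradiction. ∎

## 7 Conclusion

For agents with common preferences and conditionally independent signals, no network makes approximate rationality intractable at a fixed level of accuracy. The result is asymptotic, and its constants are far from practical. Determining the true dependence on $\varepsilon$ is the main open problem. In particular, we do not know whether private randomness allows an elementary bound.

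Two assumptions also deserve study. Common preferences are what make opinions comparable, and without them we have no bound on the length of chains of new opinions. The binary state is what lets an agent either discard its signal or move it to a generic type. With three states, a signal may be strong for one pair of states and arbitrarily weak for another. We do not know whether Theorem 1 extends to either setting.
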